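\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathcal G}
\newcommand{\e}{\varepsilon}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\db}{\overline{\partial}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\artanh}{artanh}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem*{kor}{Corollary}

\begin{document}

\title[The Novikov-Veselov equation with white noise data]{Global solutions of the periodic Novikov-Veselov equation with white noise data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
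The Novikov-Veselov equation
\[
\partial_tu+(\partial^3+\db^3)u+3(\partial(u\db^{-1}\partial u)+\db(u\partial^{-1}\db u))=0
\]
is solved on $\T^2$, globally in time, for large real data below the scaling regularity $H^{-1}$. The main example is white noise, for which the Lax operator is the Anderson Hamiltonian. At every energy up to the ground state energy of this operator, the solutions with mollified data and renormalized mean converge almost surely in $C(\R,H^s(\T^2))$, $s<-1$. The limit is a linear evolution of the noise with corrected frequencies, plus a remainder of subcritical regularity. Gaussian data that are rougher by a small power are covered as well. The proof is based on estimates for the Bloch solutions of a Dirac system as functions of the spectral parameter.
\end{abstract}

\maketitle

\section{Introduction}

The Novikov-Veselov equation
\begin{equation}\tag{NV}\label{NV}
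\partial_tu+(\partial^3+\db^3)u+3(\partial(u\db^{-1}\partial u)+\db(u\partial^{-1}\db u))=0,
\end{equation}
where $\partial=\frac12(\partial_x-i\partial_y)$ and $\db=\frac12(\partial_x+i\partial_y)$, arose in \cite{NV} as a flow of \emph{real valued} and \emph{periodic} potentials which preserves the zero energy spectral data of the Schrödinger operator $\partial\db+u$. For functions independent of $y$ it reduces to the Korteweg-de Vries equation (KdV). Periodic KdV is globally well-posed in $H^{-1}(\T)$ by a theorem of Kappeler and Topalov \cite{KT}. This space contains one-dimensional white noise, whose evolution was studied in \cite{QV,Oh} and, on the line, in \cite{KMV}. In two dimensions the situation is different. White noise lies in $H^s(\T^2)$ only for $s<-1$, while the scaling $u\mapsto\lambda^2u(\lambda x,\lambda y,\lambda^3t)$ makes $s=-1$ the critical regularity. So white noise is \emph{supercritical} for (NV).

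On $\R^2$ the theory has by now reached the critical regularity. Local well-posedness in $H^s(\R^2)$ was shown for $s>\frac12$ by Angelopoulos \cite{An} (see \cite{KM} for nonzero energy), for $s>-\frac34$ by Adams and Grünrock \cite{AG}, and for $s>-1$ by Chapouto, Correia and Ramos \cite{CCR}. Solutions can blow up in finite time \cite{TT}. They are global if $-\partial\db-u\ge0$: after work of Perry \cite{Pe} and of Music and Perry \cite{MP}, this was proved in the critical space $\dot H^{-1}+L^1$ by Nachman, Perry and Tataru \cite{NPT}.

Much less is known in the periodic case. The best result on rough data that we are aware of is the local well-posedness in $H^s(\T^2)$, $s>-\frac15$, for data of mean zero in \cite{AG}. That paper asks for lower regularities and for data with nonzero mean. For smooth periodic potentials there is Krichever's spectral theory \cite{Kr}, and the Fermi curve of a Schrödinger operator with positive potential is known to be an $M$-curve, see \cite{Kr,IKN}.

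Here we construct global solutions with white noise data of arbitrary strength. The Schrödinger operator is then the Anderson Hamiltonian \cite{AC}, whose definition requires the subtraction of an infinite constant from the potential. It turns out that the same constant renormalizes (NV). That randomness can overcome supercriticality is known from the work of Bourgain \cite{Bo} and of Burq and Tzvetkov \cite{BT}, and random frequency corrections appear, e.g., in \cite{OTW}. Our argument, however, uses neither an iteration of Duhamel's formula nor an invariant measure. We pass to a Dirac system by Bogdanov's Miura map \cite{Bog} and realize one half of its spectral curve as a plane with slits, as Marchenko and Ostrovskii \cite{MO} did for Hill's operator. The quotient $\nu$ of the two components of the Bloch solution is holomorphic there and satisfies $|\nu|<1$ for all times, however rough and large the data are. This bound implies a Lipschitz estimate in the spectral parameter, which is strong enough to transfer cancellations of the \emph{linear} evolution to the nonlinear one. Convergence then follows from the argument principle, used in the spectral plane in the spirit of \cite{AP}.

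We point out that the data are real, that the energy may not exceed the ground state energy, and that solutions are understood, as in \cite{KT,NPT}, as limits of smooth solutions.

\section{General arguments and main results}

Let $z=x+iy$, $\Lambda=\Z+i\Z$ and $\T^2=\C/2\pi\Lambda$. The symbol $\int$ without further indication denotes the mean value over $\T^2$. For $k=k_1+ik_2\in\Lambda$ we set
\[
e_k=e^{i(k_1x+k_2y)},\qquad \widehat f(k)=\int f\,\overline{e_k},\qquad \|k\|=\max(|k_1|,|k_2|),\qquad \lb k\rb=(1+|k|^2)^{\frac12}.
\]
Then $\partial e_k=\frac i2\overline ke_k$, $\db e_k=\frac i2ke_k$, and the linear part of (NV) multiplies $\widehat u(k)$ by $e^{it\varphi(k)}$, where $\varphi(k)=\frac14\Re k^3$. The multipliers $\db^{-1}\partial$ and $\partial^{-1}\db$ annihilate constants. The mean $\mu$ of a solution is conserved, and $v=u-\mu$ solves the equation at nonzero energy
\begin{equation}\label{NVE}
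\partial_tv+(\partial^3+\db^3)v+3\big[\partial(v\db^{-1}\partial v)+\db(v\partial^{-1}\db v)+\mu(\db^{-1}\partial^2+\partial^{-1}\db^2)v\big]=0 .
\end{equation}

Let $\gamma_k$, $k\in\Lambda\setminus\{0\}$, be centered, rotation invariant complex Gaussians of a common variance $\sigma^2>0$, independent except for $\gamma_{-k}=\overline{\gamma_k}$. Given $\alpha\ge0$ and a real radial Schwartz function $\varrho$ with $\varrho(0)=1$ we put
\[
\xi=\sum_{k\ne0}|k|^\alpha\gamma_ke_k,\qquad \xi_n=\sum_{k\ne0}\varrho(k/n)|k|^\alpha\gamma_ke_k,\qquad c_n=4\sigma^2\sum_{k\ne0}\varrho(k/n)^2|k|^{2\alpha-2}.
\]
Almost surely $\xi\in H^s(\T^2)$ if and only if $s<-1-\alpha$. For $\alpha=0$ this is white noise, and $c_n\sim8\pi\sigma^2\log n$. Let $E_n$ be the lowest eigenvalue of $-\partial\db-\xi_n+c_n$ on $\T^2$.

\begin{theorem}\label{random}
There is $\alpha_0>0$ such that for $0\le\alpha<\alpha_0$ and $\sigma>0$ the following holds almost surely. The sequence $(E_n)$ has a finite limit $E_\infty$. For every $E\le E_\infty$ the smooth solutions $u_n$ of \eqref{NV} with
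\[
u_n(0)=\xi_n-c_n+\min(E,E_n)
\]
are global, and there is a distribution $u$ with $u(0)=\xi+E$ such that
\[
u_n+c_n\longrightarrow u\quad\text{in }C([-T,T],H^s(\T^2))\quad\text{for all }T>0,\ s<-1-\alpha .
\]
Moreover, there are real numbers $\omega_k$ and finite random constants $C_T$ with
\begin{equation}\label{structure}
|\widehat u(t,k)-e^{it\omega_k}\widehat\xi(k)|\le C_T|k|^{-\frac14}\qquad(k\ne0,\ |t|\le T).
\end{equation}
Two choices of $\varrho$ lead almost surely to the same $E_\infty$ and the same $u$.
\end{theorem}

For $E<E_\infty$ and large $n$ the data are simply $\xi_n-c_n+E$. The theorem implies that the bracket in \eqref{NVE} converges as a distribution, although $\mu\to-\infty$. By \eqref{structure} the solution stays exactly as rough as $\xi$, while the remainder lies in $H^s$ for all $s<-\frac34$.

Theorem \ref{random} is derived from a deterministic result. We call $b\in C^\infty(\T^2)$ a \emph{gradient} if $b=\db\Phi$ with a real, not necessarily periodic $\Phi$. The Miura map is
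\[
\mathcal M(b)=-\partial b-|b|^2,\qquad\text{so that}\qquad(\partial\db+\mathcal M(b))e^\Phi=0 .
\]
For a square $Q\subset\Lambda$ consisting of $L\times L$ points let $\lb Q\rb=\min_Q\lb k\rb$, and call $Q$ \emph{admissible} if $L\le\lb Q\rb$. We fix a small absolute constant $\e>0$ and write $\beta_k(t)=e^{it\varphi(k)}\widehat b(k)$. Let $\mathcal B(A,T)$ be the set of gradients such that
\begin{align}
\Big|\sum_{k\in Q}\beta_k(t)e_k(z)\Big|&\le AL\lb Q\rb^{-1+\e},\label{H1}\\
\Big|\sum_{k\in Q}\beta_{k+l}(t)\overline{\beta_k(t)}e_k(z)\Big|&\le AL\lb Q\rb^{-1+\e}\lb Q+l\rb^{-1+\e},\label{H2}\\
|d(b)|&\le A,\qquad\text{where }d(b):=\sum_{k\ne0}(k/\overline k)^2|\widehat b(k)|^2,\label{H3}
\end{align}
for all $z$, all $|t|\le T$, all admissible $Q$, and all $l\ne0$ for which $Q+l$ is admissible. The first two conditions express square root cancellation for the linear evolution. The number $d(b)$ will appear as a drift velocity. These conditions do not bound $\|b\|_{L^2}$, which is the critical norm.

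\begin{theorem}\label{determ}
Let $b_n\in\mathcal B(A,T)$, and assume that $d(b_n)$ and each $\widehat b_n(k)$ converge as $n\to\infty$. Then the smooth solutions $u_n$ of \eqref{NV} with $u_n(0)=\mathcal M(b_n)$ are global, and $u_n-\int u_n$ converges in $C([-T,T],H^s(\T^2))$ for $s<-1-\e$. The limit depends only on the limits of $d(b_n)$ and $\widehat b_n(k)$. There are real numbers $\omega_{n,k}$, convergent as $n\to\infty$, with
\begin{equation}\label{structuren}
|\widehat u_n(t,k)-e^{it\omega_{n,k}}\widehat u_n(0,k)|\le C(A,T)|k|^{-\frac14}\qquad(k\ne0,\ |t|\le T).
\end{equation}
\end{theorem}

In exponents, $a+$ stands for $a+C\e$ with an absolute constant $C$, which increases finitely many times. The number $\e$ is chosen small compared with the last of these constants.

\section{The Miura map and the spectral curve}

For smooth real data the energy method gives a unique smooth local solution of (NV), which persists as long as its $H^3$-norm is bounded. Indeed, with $V=\db^{-1}\partial u$ the top order nonlinear terms are the transport term $V\partial u+\overline V\,\db u$ and the product of $u$ with a skew-adjoint multiplier with Lipschitz symbol applied to $u$. Hence $\frac d{dt}\|u\|_{H^m}^2\lesssim\|u\|_{H^3}\|u\|_{H^m}^2$.

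We recall the algebra of \cite{NV,Bog}. With $H=\partial\db+u$, $P=\partial^3+\db^3+3V\partial+3\overline V\,\db$ and $f=6\Re\partial V$, equation (NV) reads $\partial_tH=[H,P]-fH$. Let $u(0)=\mathcal M(\db\Phi_0)$, and let $\tau(t)$ be the principal eigenvalue of $H(t)$ on the periodic multiples of $e^{\Phi_0}$. It is simple, and first order perturbation theory gives $\dot\tau=O(|\tau|)$. Thus $\tau\equiv0$, and the positive eigenfunction $e^{\Phi(t)}$ can be normalized by $(\partial_t+P)e^\Phi=0$. This means that $u=\mathcal M(b)$ with $b=\db\Phi$ and
\[
\partial_t\Phi+2\Re(\Phi_{zzz}+\Phi_z^3-3W\Phi_z)=0,\qquad W=\db^{-1}\partial|b|^2 .
\]
We will work with the Dirac system
\begin{equation}\label{D}
\db\psi_1=b\psi_2,\qquad\partial\psi_2=\overline b\psi_1
\end{equation}
for $\Psi=(\psi_1,\psi_2)$. It implies $H(\psi_1+\psi_2)=0$. Let $J$ exchange the two components, and put
\[
\mathcal P=\partial^3+\db^3-3W\partial-3\overline W\,\db-3J(\Phi_{zz}\partial+\Phi_{\overline z\,\overline z}\db).
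\]
For a solution of \eqref{D} the product rule gives $\db(\mathcal P\Psi)_1-b(\mathcal P\Psi)_2=-(\partial_tb)\psi_2$. Both \eqref{D} and $\mathcal P$ are invariant under the conjugation $\Psi\mapsto(\overline{\psi_2},\overline{\psi_1})$. Therefore $\partial_t+\mathcal P$ maps time dependent solutions of \eqref{D} to solutions of \eqref{D}.

A \emph{Bloch solution} with exponents $(\lambda,p)\in\C^2$ is a nonzero solution which is $e^{i(\lambda x+py)}$ times a periodic function. Its multipliers $e^{2\pi i\lambda}$, $e^{2\pi ip}$ are both real if and only if $(\Re\lambda,\Re p)\in\frac12\Z^2$. We also write
\[
\lambda x+py=\kappa z+\theta\overline z,\qquad\theta=\tfrac12(\lambda+ip),\qquad\kappa=\lambda-\theta .
\]

\begin{lemma}\label{zeros}
For a Bloch solution, either $|\psi_1|\ne|\psi_2|$ everywhere, or $\psi_1$ has no zeros and $\psi_2=c\overline{\psi_1}$ with a constant $|c|=1$. In the second case the multipliers are real. If they are not both real, then the Bloch solution is unique up to a factor.
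\end{lemma}

\begin{proof}
For $c\in\C$ the function $f_c=c\psi_1+\overline{c\psi_2}$ solves
\begin{equation}\label{Vekua}
\db f=b\overline f .
\end{equation}
We show that $f_c$ has no zeros unless $f_c\equiv0$. By the similarity principle \cite{Ve}, on a disc of radius $R$ we have $f_c=e^sh$ with $h$ holomorphic and $|s|\lesssim R$; here $s$ is the Cauchy transform of $b\overline{f_c}/f_c$ over the disc. So the zeros are isolated and have positive index. Since $f_c$ grows at most exponentially, Jensen's formula allows only $O(R)$ zeros in $|z|\le R$. On the other hand $f_c(z+\omega)=f_{c\rho}(z)$, where $\rho$ is the multiplier of the period $\omega$. The periods with $\rho/|\rho|$ close to $1$ have positive density, and a zero of positive index is stable. So a single zero would produce $\gtrsim R^2$ of them.

This proves the alternative. A two-dimensional space of Bloch solutions contains a nonzero element with $|\psi_1(0)|=|\psi_2(0)|$, which gives the last claim.
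\end{proof}

We are interested in solutions of the form
\begin{equation}\label{form}
\Psi=e^S(1,\nu),\qquad S=i(\lambda x+py)+g,\qquad g,\nu\text{ periodic},\quad|\nu|\le1 .
\end{equation}
For these \eqref{D} becomes
\begin{equation}\label{Ric}
\db S=b\nu,\qquad\partial\nu+\nu\partial S=\overline b .
\end{equation}
In particular $i\theta=\int b\nu$ is bounded. By elliptic regularity $\nu$ and $g-\int g$ are bounded in $C^\infty(\T^2)$ as long as $\lambda$ is bounded. The next proposition is a version, for \eqref{D}, of the $M$-curve property in \cite{Kr,IKN}; compare also the Harnack curves of \cite{KOS}. We give a direct proof.

\begin{prop}\label{curve}
Let $b\in C^\infty(\T^2)$. There is a locally finite family of disjoint compact vertical segments or points $I_k$, $k\in\Lambda$, and there are solutions \eqref{form} with $\int g=0$ and $|\nu|<1$, where $p,g,\nu$ are holomorphic in $\lambda\in D:=\C\setminus\bigcup I_k$, with the following properties.
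\begin{enumerate}[(a)]
\item Up to constant factors these are all solutions \eqref{form} whose multipliers are not both real. The function $p$ is univalent. Its real part extends continuously to $\C$, is nonincreasing in $\Im\lambda$, and
\[
I_k=\{\lambda:\Re\lambda=k_1/2,\ \Re p=k_2/2\}.
\]
\item If $I_k$ is a point, it is a removable singularity. Otherwise let $4r_k$ be its length and $\lambda_k$ its center, and write $\lambda=\lambda_k+r_k(\zeta-\zeta^{-1})$ with $|\zeta|>1$. Then $p,g,\nu$ extend continuously to $|\zeta|=1$, and for every $z$ the function $\nu$ maps the unit circle bijectively onto itself.
\end{enumerate}
\end{prop}

We call the $I_k$ \emph{slits}. For a point we put $r_k=0$, and statements involving $\zeta$ are then void.

\begin{proof}
\emph{Step 1: Counting.} Let $\Sigma$ be the set of exponents of solutions \eqref{form} whose multipliers are not both real. Let $\ell=m_1\lambda+m_2p$ with $(m_1,m_2)\in\Z^2\setminus\{0\}$. We claim that each complex line $\ell=\ell_0$ with $2\Re\ell_0\notin\Z$ meets $\Sigma$ in exactly one point, which depends holomorphically on $\ell_0$.

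On this line \eqref{D} is an eigenvalue problem for a first order elliptic operator on $\T^2$. By Lemma \ref{zeros} each eigenvalue has a \emph{type}, which records the dominating component of the periodic eigenfunction and its two winding numbers. By compactness of normalized eigenfunctions the type is locally constant, also under variation of $b$. Translation of the exponents by $(-m_2,m_1)$ changes the type. Hence the spectrum is not the whole line, and so it is discrete. The points of $\Sigma$ are the eigenvalues of one particular type, and they remain bounded when $b$ is replaced by $sb$, $0\le s\le1$, since $\theta$ does. So their total algebraic multiplicity is independent of $s$. For $s=0$ it equals one. This proves the claim, and shows that the eigenvalue is algebraically simple.

\emph{Step 2: Proof of (a).} By Step 1, $\Sigma$ is a Riemann surface, covered by graphs over strips. Since $\theta$ is bounded, no $\ell$ is constant on such a graph. So each $\ell$ is an open map on $\Sigma$ which takes a dense set of values only once, and hence it is injective. Thus $\Sigma$ is the graph of a univalent function $p$ over an open set $D$, which contains the strips $2\Re\lambda\notin\Z$, and $p'$ omits the rationals. On each strip $p'$ is either equal to $i$ or open, so it omits $\R$. As $\Re p+\Im\lambda$ is bounded, we get $\Im p'>0$, i.e.\ $\Re p$ decreases along vertical lines.

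If $\lambda\to\lambda_0\notin D$, then by compactness all cluster values of $\Re p$ lie in $\frac12\Z$. The cluster set from one side is connected. So $\Re p$ has continuous one-sided limits on each line $\Re\lambda=k_1/2$. They agree on $D$, and they are constant on each component of the complement of $D$ in this line. Hence they agree everywhere, and (a) follows. Local finiteness is due to the boundedness of $\theta$.

\emph{Step 3: A comparison principle.} Let $f,\tilde f$ be solutions of \eqref{Vekua} without zeros, such that $w=\log(f/\tilde f)$ is the sum of a periodic function and a nonzero real linear function. We claim that $f/\tilde f$ is nowhere real. Otherwise we may assume $w(z_0)=0$, after multiplying $\tilde f$ by a real number and choosing the branch. Then $z_0$ is a zero of $f-\tilde f$ of positive index, so $w$ has positive local degree at $z_0$. By \eqref{Vekua} we have $|\db w|=2|b||\sin\Im w|$, so the Jacobian $\mathcal J$ of $w$ is $\ge-C(\Im w)^2$. Let $0\le h\le1/\tau$ be a bump function of integral one supported in $[-\tau,\tau]$. Then
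\[
\int h(\Im w)\mathcal J=0
\]
by Stokes' theorem, because $\Im w$ and $d\Re w$ are periodic. The negative part of $\mathcal J$ contributes $O(\tau)$. The positive part contributes $\gtrsim1$ by the area formula, since $w$ covers a fixed disc around $0$ with positive degree. This is a contradiction for small $\tau$.

\emph{Step 4: Proof of (b).} Points are removable by boundedness. If $r_k>0$, then $p$ extends across $|\zeta|=1$ by reflection. At such a point the Bloch solutions are spanned by the pairs $(f,\overline f)$, where $f$ runs through the real vector space $F_\zeta$ of solutions of \eqref{Vekua} with the given real multipliers. Its nonzero elements have no zeros. A limit of solutions \eqref{form} gives an element $f_c$ with $\log f_c-i(\lambda x+py)$ periodic, and by homotopy all nonzero elements of $F_\zeta$ have this form. So Step 3 applies to $f\in F_\zeta$ and $\tilde f\in F_{\tilde\zeta}$ whenever $\lambda(\zeta)\ne\lambda(\tilde\zeta)$. It shows first that $\dim F_\zeta=1$. Hence $g$ and $\nu$ extend continuously, with $\nu=\overline f/f$. By reflection and Hopf's lemma $\nu$ is a covering of the unit circle. Step 3 also shows that $\nu(\zeta)=\nu(\tilde\zeta)$ forces $\lambda(\zeta)=\lambda(\tilde\zeta)$. An endpoint of $I_k$ corresponds to only one $\zeta$, so the covering has one sheet.
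\end{proof}

Now let $b=b(t)$ evolve as above. It is classical that the curve is conserved, see \cite{Ta}. In our setting, $(\partial_t+\mathcal P)\Psi$ is a solution of \eqref{D} which differs from $i\dot py\Psi$ by a function with the multipliers of $\Psi$. Since $p$ is algebraically simple for $2\Re\lambda\notin\Z$, we get $\dot p=0$. So $p$ and the slits do not depend on $t$, and $(\partial_t+\mathcal P)\Psi$ is a multiple of $\Psi$. From now on we keep the normalization $\int g=0$ only at $t=0$, and require
\begin{equation}\label{norm}
\int\partial_tS=-\int(\mathcal P\Psi)_1/\psi_1,\qquad\text{so that}\qquad(\partial_t+\mathcal P)\Psi=0 .
\end{equation}
Then $S$ is still holomorphic on $D$ and continuous up to the slits. As $\mathcal P$ commutes with the conjugation,
\begin{equation}\label{chi}
\chi:=\psi_2/\overline{\psi_1}=\nu e^{2i\Im S}\quad\text{is independent of $z$ and $t$ on every slit.}
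\end{equation}

\section{The curve at high frequencies}

Let $\G$ be the set of $\lambda$ with distance at least $\frac1{100}$ from $\frac12\Lambda$. For integers $R$ let $\Gamma_R$ be the boundary of the square $|\Re\lambda|,|\Im\lambda|\le\frac R2+\frac14$. For $f$ holomorphic on $D$ we define the singular part and the residue at $I_k$ by
\[
f_k(\lambda)=\frac1{2\pi i}\oint_{I_k}\frac{f(\lambda')}{\lambda-\lambda'}\,d\lambda',\qquad\res_kf=\frac1{2\pi i}\oint_{I_k}f\,d\lambda .
\]
If $f\to0$ as $\lambda\to\infty$ in $\G$, then $f=\sum_kf_k$ by Cauchy's formula on $\Gamma_R$. We will see that $\Gamma_R\subset D$ for large $R$. We begin with three local lemmas.

\begin{lemma}\label{annulus}
Let $\nu$ be holomorphic on $1\le|\zeta|\le R$, let $|\nu|<1$ for $|\zeta|>1$, and let $\nu$ map the unit circle bijectively onto itself. Then
\begin{equation}\label{Herglotz}
\frac{1+\nu}{1-\nu}=a\,\frac{\zeta+w}{\zeta-w}+m_0(\zeta),
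\end{equation}
where $|w|=1$, $a$ is the mean of the real part of the left hand side over $|\zeta|=R$, and $m_0$ is holomorphic on $1/R\le|\zeta|\le R$ and imaginary on the unit circle. The number $\eta=\max_{|\zeta|=R}|\nu|$ satisfies $\eta\ge1/R$. If $\eta$ is small, then $\nu=w/\zeta+O(\eta)$.
\end{lemma}

\begin{proof}
On the unit circle the left hand side is imaginary, apart from one simple pole $w$. Reflection gives \eqref{Herglotz}. The winding number of $\nu$ is $-1$, so Jensen's formula gives $\eta\ge1/R$. For small $\eta$ it follows that $a=1+O(\eta)$ and that $m_0=O(\eta)$ on $|\zeta|=R$, hence on the whole annulus. Now solve \eqref{Herglotz} for $\nu$.
\end{proof}

\begin{lemma}\label{local}
Let $\delta$ be small, let $I_k$ lie within distance $\delta$ of $\overline k/2$, and put $R=1/(5r_k)$. Let $g,\nu$ be holomorphic on $1<|\zeta|<R$ and continuous up to the boundary. Suppose that for constants $|w|=1$, $|\nu_*|\le1$ and $g_*$
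\[
\nu e^{2i\Im g}=w/\zeta+O(\delta)\ \text{ on }|\zeta|=1,\qquad|g-g_*|+|\nu-\nu_*|\lesssim\delta\ \text{ on }|\zeta|=R .
\]
Then for $\lambda\in\G$
\[
\nu_k(\lambda)=r_k\frac{we^{-2i\Im g_*}(1-|\nu_*|^2)+O(\delta)}{\lambda-\overline k/2},\qquad|g_k(\lambda)|\lesssim r_k\frac{|\nu_*|+\delta}{|\lambda-\overline k/2|}.
\]
\end{lemma}

\begin{proof}
Let $m=e^{g-g_*}$, $n=\nu m$ and $w'=we^{-2i\Im g_*}$. On the unit circle $n=(w'/\zeta+O(\delta))\overline m$. Split the Laurent series into their parts with nonnegative and negative exponents. The values on $|\zeta|=R$ give $m_+=1+O(\delta)$ and $n_+=\nu_*+O(\delta)$ for $|\zeta|\le2$. The boundary relation gives $n_-=w'\overline{m_+}/\zeta$ and $n_+=w'\overline{m_-}/\zeta$, up to errors $O(\delta\|m\|_{L^2})$ in $L^2$ of the unit circle. Hence $\|m\|_{L^2}\lesssim1$, and on $|\zeta|=2$
\[
m=1+w'\overline{\nu_*}/\zeta+O(\delta),\qquad\nu=\frac{\nu_*+w'/\zeta}{1+w'\overline{\nu_*}/\zeta}+O(\delta).
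\]
Compute the singular parts on this circle, using $d\lambda'=r_k(1+\zeta^{-2})d\zeta$.
\end{proof}

The third lemma recovers the potential from $\nu$ without any regularity assumption.

\begin{lemma}\label{Fourier}
Let $b$ be a gradient, $\lambda\in D$ and $\|\nu\|_{L^\infty(\T^2)}\le\frac12$. Then for all $k\in\Lambda$
\[
\overline{\widehat b(k)}=i(\kappa-\overline k/2)\int e_k\nu+O\big((|\kappa|+|k|)\|\nu\|_{L^\infty}\|\nu\|_{L^2}^2\big).
\]
\end{lemma}

\begin{proof}
Put $Y=\Phi-\artanh\nu$ and $Z=S+\frac12\log(1-\nu^2)$. Then \eqref{Ric} turns into $\partial Y=\nu\partial Z$, $\db Z=\nu\db Y$. By Plancherel, $\|\partial Y\|_{L^2}=\|\db Y\|_{L^2}$ and $\|\partial Z-i\kappa\|_{L^2}\le\|\db Z\|_{L^2}$. It follows that $\|\partial Y\|_{L^2}\lesssim|\kappa|\|\nu\|_{L^2}$ and $\|\partial Z-i\kappa\|_{L^2}\lesssim|\kappa|\|\nu\|_{L^\infty}\|\nu\|_{L^2}$. Now integrate
\[
\overline b=(\partial+i\kappa)\nu+\nu(\partial Z-i\kappa)+\partial(\artanh\nu-\nu)
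\]
against $e_k$.
\end{proof}

Suppose that $|\theta|+\|\nu\|_{L^2}\lesssim|k|^{-1+}$ and $\|\nu\|_{L^\infty}\lesssim|k|^{-\gamma+}$ on the circle $|\lambda-\overline k/2|=\frac15$, where $\gamma\in\{\frac13,\frac12\}$, and that this circle encloses $I_k$ and no other slit. Dividing by $\lambda-\overline k/2$ and integrating over the circle we obtain, for large $|k|$,
\begin{equation}\label{resformula}
\overline{\widehat b(k)}=i\int e_k\res_k\nu+O(|k|^{-1-\gamma+}).
\end{equation}

\begin{prop}\label{direct}
Let $b$ be a gradient satisfying \eqref{H1} at $t=0$. There is an integer $K_0$ such that the following holds at $t=0$. Here $K_0$ and all constants depend only on $A$.
\begin{enumerate}[(a)]
\item Every $\lambda\in\G$ with $N=|\lambda|\ge K_0/4$ lies in $D$, and
\[
\theta(-\lambda)=-\theta(\lambda),\qquad|\theta|+\|\nu\|_{L^2}\lesssim N^{-1+},\qquad\|g\|_{L^\infty}+\|\nu\|_{L^\infty}\lesssim N^{-\frac12+}.
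\]
\item For $R\ge K_0$ the slits inside $\Gamma_R$ are those with $\|k\|\le R$, and $|\theta|\lesssim1$ on $D$.
\item For $\|k\|>K_0$ we have $|\lambda-\overline k/2|+|\theta|\lesssim|k|^{-1+}$ on $I_k$, and there is $|w_k|=1$ with
\begin{gather}
\chi=w_k/\zeta+O(|k|^{-1+})\ \text{ on }I_k,\qquad ir_kw_k=\overline{\widehat b(k)}+O(|k|^{-\frac32+}),\label{slitdata}\\
\theta_k(\lambda)=-r_k^2\,\frac{1+O(|k|^{-1+})}{\lambda-\overline k/2}\qquad\text{for }|\lambda-\overline k/2|\ge\tfrac1{100}.\label{thetak}
\end{gather}
\end{enumerate}
\end{prop}

\begin{proof}
(a) For dyadic $M$ the shell $\Lambda_M=\Lambda\cap([-2M,2M)^2\setminus[-M,M)^2)$ consists of twelve admissible squares. So \eqref{H1} gives
\begin{equation}\label{twonorms}
|\widehat b(k)|\lesssim\lb k\rb^{-1+\e},\qquad\|b\|_{B^{-\e}_{\infty,\infty}}\lesssim1 .
\end{equation}
By the usual paraproduct estimates, multiplication by $b$ or $\overline b$ maps $W^{2\e,q}$ to $W^{-2\e,q}$, $q=2,4$, and $C^{\frac14}$ to $B^{-\e}_{\infty,\infty}$. Let $\theta$ be a free parameter with $|\theta|\le\frac1{200}$, and $\kappa=\lambda-\theta$. For the periodic factor $(\mu_1,\mu_2)$ of a Bloch solution, \eqref{D} is equivalent to
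\begin{equation}\label{LS}
\mu_2=(\partial+i\kappa)^{-1}(\overline b\mu_1),\qquad\mu_1=\int\mu_1+\mathcal T\mu_1,\qquad i\theta\int\mu_1=\int b\mu_2,
\end{equation}
where $\mathcal T\mu_1=(\db+i\theta)^{-1}(b\mu_2-\int b\mu_2)$, with $\mu_2$ given by the first equation.

Let $\mu_1$ have norm one in $W^{1-2\e,4}\subset H^{1-2\e}\cap C^{\frac14}$. Cauchy-Schwarz and \eqref{twonorms} give
\[
|\widehat\mu_2(m)|\lesssim\lb m\rb^{-1+}\lb\overline m+2\kappa\rb^{-1}.
\]
Hence $\|\mu_2\|_{H^{2\e}}\lesssim N^{-1+}$ and, by Hausdorff-Young, $\|\mu_2\|_{W^{2\e,4}}\lesssim N^{-\frac12+}$. Consider the smooth dyadic piece of $\mu_2$ with $\lb\overline m+2\kappa\rb\sim L$. It is $O(LN^{-1+})$ for $L\le N^{\frac12}$, and $O((L+N)^\e/L)$ for larger $L$. So $\|\mu_2\|_{L^\infty}\lesssim N^{-\frac12+}$. Thus $\mathcal T$ has norm $O(N^{-\frac12+})$ on $W^{1-2\e,4}$, and up to a factor $\mu_1=(1-\mathcal T)^{-1}1$. The function $\int b\mu_2=O(N^{-1+})$ is holomorphic in $\theta$. By Rouch\'e's theorem the last equation in \eqref{LS} has exactly one root. The resulting solution has the form \eqref{form}, and its multipliers are not both real. This proves the estimates.

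Since $H$ is its own transpose, the Fredholm alternative gives a solution of $H\psi=0$ with exponents $(-\lambda,-p)$. The form $e^{2\Phi}(\partial(e^{-\Phi}\psi)dz-\db(e^{-\Phi}\psi)d\overline z)$ is closed and has nontrivial multipliers. So it has a primitive $e^\Phi\tilde\psi$ with the same multipliers, and $(\psi+\tilde\psi,\psi-\tilde\psi)$ solves \eqref{D}. Uniqueness of the root shows that $\theta$ is odd.

(b) Far out, $\C\setminus D$ is contained in the discs of radius $\frac1{100}$ about the points $\overline k/2$. Along the vertical diameter of such a disc $\Re p$ is monotone, and its values at the ends are close to $\frac{k_2}2\pm\frac1{100}$. So the disc contains $I_k$ and no other slit. Since $p$ is univalent, it maps the connected part of $D$ inside $\Gamma_{K_0}$ into the interior of the Jordan curve $p(\Gamma_{K_0})$. This bounds $\theta$ there. Near the other slits the bound follows from (c) and the maximum principle.

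(c) Put $\delta=|k|^{-1+}$ and $R=1/(5r_k)$. The ellipse $|\zeta|=R$ lies well inside the annulus $\frac1{10}\le|\lambda-\overline k/2|\le\frac3{10}$. By (a) and Cauchy's formula, $\eta(z)=\max_{|\zeta|=R}|\nu|$ satisfies $\|\eta\|_{L^2}\lesssim\delta$ and is uniformly small. Lemma \ref{annulus} gives $r_k\lesssim\delta$, and shows that $\arg(\zeta\nu)$ oscillates by $O(\eta(z))$ on the unit circle. Because of \eqref{chi} and $\int g=0$,
\begin{equation}\label{argchi}
\arg\chi=\int\arg(e_k\nu)\qquad\text{at }t=0
\end{equation}
on every slit, with continuous branches. This gives the first formula in \eqref{slitdata}. The second follows from \eqref{resformula} and Lemma \ref{local}, applied with $w=w_k\overline{e_k}$, $g_*=\nu_*=0$ and error $|k|^{-\frac12+}$, once we have located the slit.

On the slit $\Re p=-\Im(\lambda-2\theta)$ equals $k_2/2$, so $\Im(\theta+r_k/\zeta)$ is constant on $|\zeta|=1$. The function $\theta-\theta_k$ is holomorphic and $O(\delta)$ on a disc of fixed size about $\overline k/2$. Thus $\Im(\theta_k+r_k/\zeta)$ is constant up to $O(r_k\delta)$ in $C^2$ of the unit circle, and therefore $\theta_k=-r_k(1+O(\delta))/\zeta$ for $|\zeta|\ge1$. This implies \eqref{thetak}. It also implies $|\theta|\lesssim\delta$ on $I_k$, and then $|\lambda-\overline k/2|=2|\Im\theta|\lesssim\delta$.
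\end{proof}

Every smooth gradient satisfies \eqref{H1} with some $A$. For smooth $b$ more can be said. The operator $(\partial+i\kappa)^{-1}:H^{m+1}\to H^m$ has norm $O(1/N)$, so \eqref{LS} can be solved in every $H^m$. Expanding $(\partial+i\kappa)^{-1}$ in finite geometric series we see that $\theta$, $\nu$ and $g-\int g$ have complete asymptotic expansions in positive powers of $1/\lambda$, as $\lambda\to\infty$ in $\G$. They are valid in $C^\infty(\T^2)$, locally uniformly in $t$.

\begin{prop}\label{smooth}
If $b$ is a gradient, then $r_k$ decays faster than any power of $|k|$, and the smooth solution with $u(0)=\mathcal M(b)$ is global.
\end{prop}

\begin{proof}
By the expansion $\nu\sim\sum_{j\ge1}\nu^{(j)}\lambda^{-j}$ the residues $\res_k\nu$ decay rapidly, and $|\res_k\nu|\sim r_k$ by Lemma \ref{annulus}. From $\nu=\sum\nu_k$ and $|\nu|\le1$ we get
\[
|\nu^{(j)}|=\Big|\sum_k\res_k(\lambda^{j-1}\nu)\Big|\lesssim_j\sum_kr_k\lb k\rb^{j-1},
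\]
which is independent of $t$. By \eqref{Ric}, $\partial S=i\lambda+\mathcal S(b\nu)$ with the singular integral $\mathcal Sf=\db^{-1}\partial f-\int f$. Hence
\[
i\nu^{(1)}=\overline b,\qquad\partial\nu^{(j)}=-i\nu^{(j+1)}-\sum_{l=1}^{j-1}\nu^{(l)}\mathcal S(b\nu^{(j-l)}).
\]
By induction on $m$, all $\nu^{(j)}$ are bounded in all $W^{m,q}$, $q<\infty$, uniformly in $t$. So $\|u(t)\|_{H^3}$ remains bounded.
\end{proof}

\section{The a priori estimates}

In this section $b(0)\in\mathcal B(A,T)$ and $|t|\le T$. Unless otherwise stated, constants depend only on $A$ and $T$. To leading order $S$ grows like $it\kappa^3$, and this phase oscillates by about $|k|$ along $I_k$. We remove the oscillation with the function
\[
\Omega=\kappa^3+\tfrac34\sum_{\|m\|>K_0}m^2\theta_m .
\]
Let $\theta^{lo}=\sum_{\|m\|\le K_0}\theta_m$. We put $\omega_k=\varphi(k)$ for $\|k\|\le K_0$, and otherwise
\[
\omega_k=\varphi(k)+\tfrac32\Re\Theta_k(\overline k/2),\qquad\Theta_k=-k^2\theta^{lo}+\sum_{\|m\|>K_0,\ m\ne k}(m^2-k^2)\theta_m .
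\]

\begin{lemma}\label{freq}
The function $\Omega$ is uniformly bounded on bounded subsets of $D$, and $2\Re\Omega=\omega_k+O(\lb k\rb^{-1+})$ on $I_k$. On a square $Q$ with side $L\le\lb Q\rb^{\frac13}$ the function $\omega_k-\varphi(k)$ is affine up to an error $O(\lb Q\rb^{-\frac13+})$.
\end{lemma}

\begin{proof}
For $R\ge K_0$ let $\tau_R=\sum_{\|m\|>R}m^2\theta_m$. This function is odd, since $\theta$ is. We have $r_m^2=|\widehat b(0,m)|^2+O(|m|^{-\frac52+})$ by \eqref{slitdata}. So differentiating \eqref{thetak} gives, for $|\lambda|\le R/4$,
\begin{equation}\label{tail}
\tau_R'(\lambda)=4d(b(0))-4\sum_{0<\|m\|\le R}(m/\overline m)^2|\widehat b(0,m)|^2+O(R^{-\frac12+}+|\lambda|R^{-1+}).
\end{equation}
By \eqref{H3} this is $O(R^{0+})$. Together with $\tau_R(0)=0$ we get the first claim. It remains to consider large $M=|k|$.

On $I_k$ we have $\overline\kappa=k/2-\theta$, and therefore $2\Re\kappa^3=\varphi(k)-\frac32\Re(k^2\theta)+O(M^{-1+})$. Hence $2\Re\Omega=\varphi(k)+\frac32\Re\Theta_k+O(M^{-1+})$. Near $\overline k/2$, with $R\sim M$ such that \eqref{tail} applies,
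\[
|\Theta_k'|\lesssim1+\sum_{K_0<\|m\|\le R,\ m\ne k}\frac{Mr_m^2}{|k-m|}+\sum_{\|m\|>R}\frac{M^2r_m^2}{|m|^2}+|\tau_R'|\lesssim M^{0+}.
\]
As $I_k$ lies within $O(M^{-1+})$ of $\overline k/2$, the second claim follows.

Finally let $k\in Q$. The terms of $\Theta_k(\overline k/2)$ with $m$ within distance $L$ of $Q$ add up to $O(L^2M^{-1+})$. The sum of the other terms is a smooth function of a continuous variable $k$. Its second derivatives are
\[
\lesssim\frac1M+\sum_m\frac{(M+|m|)r_m^2}{|k-m|^2}\lesssim M^{-1+}.
\]
So it is affine up to $O(L^2M^{-1+})$ as well.
\end{proof}

From now on we write
\[
g=S-i(\lambda x+py+t\Omega),
\]
which agrees with the former $g$ at $t=0$. By \eqref{chi},
\begin{equation}\label{bc}
\nu e^{2i\Im g}=\chi\,\overline{e_k}\,e^{-2it\Re\Omega}\qquad\text{on }I_k .
\end{equation}
We claim that $g\to0$ as $\lambda\to\infty$ in $\G$, at first without any uniformity. The asymptotic expansions give $S_z=i\kappa+O(1/\lambda)$, where the error has mean zero, and
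\[
(\mathcal P\Psi)_1/\psi_1=S_z^3+3S_zS_{zz}+S_{zzz}-3WS_z-3\Phi_z\Phi_{zz}+O(1/\lambda).
\]
The mean of this is $(i\kappa)^3+O(1/\lambda)$. Also $\Omega=\kappa^3+O(1/\lambda)$ by Proposition \ref{smooth}. So the claim follows from \eqref{norm}. In particular $g=\sum g_k$ and $\nu=\sum\nu_k$.

The following estimate is the central one. It needs no smallness of the solution.

\begin{lemma}\label{Lip}
For all $z$ and all $\lambda\in\G$ with $|\lambda|\ge C(A,T)$ we have $|\partial_\lambda g|+|\partial_\lambda\nu|\lesssim|\lambda|^{-1+}$.
\end{lemma}

\begin{proof}
For $\nu$ this follows from $|\nu|\le1$, which gives $|\nu_k'|\lesssim r_k/\operatorname{dist}(\lambda,I_k)^2$, and from $r_k\lesssim\lb k\rb^{-1+}$.

Around a slit $\arg\nu$ decreases monotonically by $2\pi$, and so does $\arg\chi$ by \eqref{argchi}. By \eqref{bc} and Lemma \ref{freq}, the oscillation of $\Im g$ on each slit is $O(1)$. Let $K\ge K_0$ be chosen below; until then constants are independent of $K$. Split $g=g^{lo}+g^{hi}$ with $g^{lo}=\sum_{\|k\|\le K}g_k$, and put
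\[
G=\sup|\Im g^{lo}|,\qquad\ell=\sup_{\|k\|>K}\ \sup_{I_k}|(g-g_k)'| .
\]
Both numbers are finite, the second one because $g$ is bounded far out in $\G$. For $\|k\|>K$ the harmonic function $\Im g_k$ vanishes at infinity and oscillates by $O(1+r_k\ell)$ on $I_k$. Therefore
\begin{equation}\label{gk}
|g_k(\lambda)|\lesssim\frac{r_k(1+r_k\ell)}{|\lambda-\overline k/2|}\qquad\text{for }|\lambda-\overline k/2|\ge\tfrac1{200}.
\end{equation}
Summing the resulting bounds for the derivatives we find
\[
\ell\lesssim G+K^{-1+}+K^{-2+}\ell,\qquad|(g^{hi})'|\lesssim K^{-1+}+K^{-2+}\ell\quad\text{inside }\Gamma_K .
\]
The function $g^{lo}$ is bounded and holomorphic on the Riemann sphere minus finitely many slits. By the open mapping theorem every horizontal line meeting its range meets the image of a slit. So $G$ is at most the sum of the oscillations of $\Im g^{lo}$ on these slits. Their total length is $O(K^{1+})$, whence
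\[
G\lesssim K^2+K^{1+}(K^{-1+}+K^{-2+}\ell).
\]
We fix $K$ so large that the terms containing $\ell$ can be absorbed. Then $G+\ell\lesssim1$, so $g^{lo}=O(1/\lambda)$, and \eqref{gk} gives the claim.
\end{proof}

\begin{prop}\label{apriori}
For $\lambda\in\G$ with $N=|\lambda|\ge C(A,T)$ we have
\begin{equation}\label{nubounds}
\|\nu\|_{L^2}\lesssim N^{-1+},\qquad\|\nu\|_{L^\infty}+\|g\|_{L^\infty}\lesssim N^{-\frac13+},
\end{equation}
and for all $k\in\Lambda$
\begin{equation}\label{bstructure}
\widehat b(t,k)=e^{it\omega_k}\widehat b(0,k)+O(\lb k\rb^{-\frac43+}).
\end{equation}
\end{prop}

\begin{proof}
Let $s_k=r_kw_ke^{-it\omega_k}$, and let $F_k(z)$ be the value of $e^{-2i\Im g}(1-|\nu|^2)$ at the point $\lambda_k^*=\overline k/2+(1+i)/4$. By \eqref{slitdata}, \eqref{bc} and Lemmas \ref{freq} and \ref{Lip} we can apply Lemma \ref{local} for large $|k|$, with $\delta=|k|^{-1+}$ and with the values at $\lambda_k^*$ as $g_*,\nu_*$. This gives
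\begin{equation}\label{nuk}
\nu_k=\frac{s_k\overline{e_k}F_k+O(|k|^{-2+})}{\lambda-\overline k/2},\qquad|g_k|\lesssim\frac{|k|^{-1+}|\nu(\lambda_k^*)|+|k|^{-2+}}{|\lambda-\overline k/2|}.
\end{equation}
The boundedly many remaining slits contribute $O(1/N)$ to $\nu$ and to $g$. Summing over large dyadic $M$ we get
\[
\nu=\sum_M\nu^M+O(N^{-1+}),\qquad\nu^M=\sum_{k\in\Lambda_M}a_k\overline{e_k}F_k,\qquad a_k=\frac{s_k}{\lambda-\overline k/2}.
\]
The $a_k$ do not depend on $z$. We have $|F_k|\le1$, and Lemma \ref{Lip} shows that
\begin{equation}\label{FLip}
|F_k-F_{k'}|\lesssim M^{-1+}|k-k'|\qquad(k,k'\in\Lambda_M).
\end{equation}

\emph{The $L^2$-estimate.} Tile $\Lambda_M$ by dyadic squares $Q$ of side $L$, for $L=1,2,\dots,M$, and let $F_Q$ be the value of $F_k$ at a corner of $Q$. Write $F_k$ as a telescoping sum along the squares containing $k$. The term belonging to $Q$ is independent of $k\in Q$, and it is $O(LM^{-1+})$ uniformly in $z$ by \eqref{FLip}. We use Plancherel on each $Q$, and Cauchy-Schwarz for the $O(M^2/L^2)$ squares of side $L$, to obtain
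\[
\|\nu^M\|_{L^2}\lesssim\sum_LLM^{-1+}\sum_Q\|a\|_{\ell^2(Q)}\lesssim M^{0+}\|a\|_{\ell^2(\Lambda_M)}\lesssim\frac{M^{0+}}{\max(M,N)} .
\]
The sum over $M$ is $O(N^{-1+})$.

\emph{The $L^\infty$-estimate.} Now take the dyadic $L$ with $L\le M^{\frac13}<2L$. On $Q$ an affine change of the frequencies amounts to a translation of $z$ and a constant phase. So \eqref{H1}, \eqref{slitdata} and Lemma \ref{freq} give
\begin{equation}\label{box}
\Big|\sum_{k\in Q}s_k\overline{e_k}\Big|\lesssim L^2M^{-\frac43+}.
\end{equation}
Let $\rho_Q$ be the distance from $2\overline\lambda$ to $Q$. Squares with $\rho_Q\le L$ occur only for $M\sim N$, and contribute $O(LM^{-1+})$ by the triangle inequality. On the others we freeze $F_k/(\lambda-\overline k/2)$. By \eqref{FLip} and \eqref{box} their contribution is
\[
\lesssim\sum_Q\frac{L^2M^{-1+}}{\rho_Q}\Big(M^{-\frac13}+\frac L{\rho_Q}\Big)\lesssim\frac{M^{\frac23+}}{\max(M,N)} .
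\]
The sum over $M$ is $O(N^{-\frac13+})$. Inserting this bound for $\nu$ into the second part of \eqref{nuk} we get the bound for $g$.

It follows that $F_k=1+O(|k|^{-\frac13+})$, so $\res_k\nu=s_k\overline{e_k}+O(|k|^{-\frac43+})$. Now \eqref{resformula} and \eqref{slitdata} give \eqref{bstructure} for large $|k|$. The other coefficients are bounded by Lemma \ref{Fourier} with a fixed $\lambda$.
\end{proof}

It remains to control the quadratic term of the Miura map.

\begin{lemma}\label{quad}
For $l\ne0$ there is a partition of $\Lambda$ into squares $Q$, depending only on $l$, such that
\[
\Big|\sum_{k\in Q}\widehat b(t,k+l)\overline{\widehat b(t,k)}\Big|\lesssim\sum_{k\in Q}\min(\lb k\rb,\lb k+l\rb)^{-\frac13}\lb k\rb^{-1+}\lb k+l\rb^{-1+}.
\]
In particular $\widehat{|b|^2}(t,l)=O(|l|^{-\frac13+})$.
\end{lemma}

\begin{proof}
Take the maximal dyadic squares whose side satisfies $L\le\min(\lb Q\rb,\lb Q+l\rb)^{\frac13}$. For them the two sides of this inequality are comparable. Insert \eqref{bstructure}, and replace $\omega_k-\varphi(k)$ by affine functions on $Q$ and on $Q+l$. The errors are acceptable, and the main term is bounded by \eqref{H2}.
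\end{proof}

\section{Convergence}

We prove Theorem \ref{determ}. Global existence is Proposition \ref{smooth}. Since $u=-\partial b-|b|^2$, the estimate \eqref{structuren} follows from \eqref{bstructure} and from Lemma \ref{quad} at the times $0$ and $t$. In particular $|\widehat u_n(t,k)|\lesssim|k|^\e$ for $k\ne0$. By Lemma \ref{quad} and dominated convergence it now suffices to show that each $\widehat b_n(t,k)$ converges uniformly on $[-T,T]$. In view of Lemma \ref{Fourier} and \eqref{nubounds} this follows from the next proposition and the convergence of $\theta$, on letting $N\to\infty$. Objects belonging to $b_n$ carry a superscript $n$.

\begin{prop}\label{conv}
Let $z\in\C$, $|t|\le T$, and let $\lambda\in\G$ be large. If $n_j\to\infty$ and $t_j\to t$ in $[-T,T]$, then $\nu^{n_j}(z,t_j,\lambda)$ converges to a limit which does not depend on the two sequences.
\end{prop}

\begin{proof}
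\emph{Step 1: The initial data.} The $b_n$ form a Cauchy sequence for the norms in \eqref{twonorms}, if $\e$ is replaced by $2\e$. Solving \eqref{LS} with this parameter we see that $\theta^n$, $g^n(0,0,\cdot)$ and $\nu_0^n:=\nu^n(0,0,\cdot)$ converge far out in $\G$. By Vitali's theorem $\theta^n$ converges on the whole region of Proposition \ref{direct}(a), and $\nu_0^n$ converges on all strips $2\Re\lambda\notin\Z$ to a function $\nu_0$. By \eqref{tail} and the convergence of $d(b_n)$, the functions $\Omega^n$ converge far out in $\G$. For the same reason the frequencies $\omega_{n,k}$ converge.

\emph{Step 2: Compactness.} Distinct slits stay at a positive distance from each other. This needs proof only for two slits inside $\Gamma_{K_0}$ on the same vertical line, say at distance $\tau$. Consider the half circles about the midpoint of the gap with radii between $\tau$ and $\frac14$. On each of them $\Re p$ changes by at least $\frac12$. So $\log(1/\tau)\lesssim1+\iint|p'|^2$, where the integral extends over a half disc. This integral is the area of the image, which is bounded.

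We drop the index $j$ and put $\nu^n=\nu^n(z,t_n,\cdot)$ and $h^n=S^n(z,t_n,\cdot)-S^n(0,0,\cdot)$. By \eqref{chi},
\begin{equation}\label{limitbc}
\nu^ne^{2i\Im h^n}=\nu_0^n\qquad\text{on the slits.}
\end{equation}
The proof of Lemma \ref{Lip} bounds the oscillation of $\Im g^n$ on bounded sets. With \eqref{nubounds} and Lemma \ref{freq} it follows that $\Im h^n$ is uniformly bounded on bounded sets. We pass to a subsequence along which all slits converge, and along which $\nu^n,\nu_0^n,h^n$ converge locally uniformly away from the limit slits, to functions $\nu,\nu_0,h$. Limit slits which are points are removable. Let $D_\infty$ be the complement of the other ones. Since $\nu$ and $\nu_0$ are small far out in $\G$, we have $|\nu|,|\nu_0|<1$ on $D_\infty$.

Near a slit of $D_\infty$ we use the coordinate $\zeta$ of the approximating slit on a fixed annulus $1\le|\zeta|\le R$. Apply \eqref{Herglotz} to $\nu^n$. The numbers $a$ have a positive limit, and along a further subsequence $w$ converges and $m_0$ converges uniformly. So $\nu^n$ converges uniformly on the annulus, and $\nu$ maps the unit circle bijectively onto itself. The same holds for $\nu_0^n$. By \eqref{limitbc} and the maximum principle, $\Im h^n$ converges uniformly on the annulus along a subsequence. Thus \eqref{limitbc} holds in the limit, and $h$ extends analytically across the unit circle. The slits of $D_\infty$ consist precisely of the points where $|\nu_0|\to1$. So $D_\infty$ does not depend on the subsequence.

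\emph{Step 3: Uniqueness.} Let $(\nu,h)$ and $(\tilde\nu,\tilde h)$ be two such limits for the same $(z,t)$, and put $G=e^{\tilde h-h}$. By Step 1 and \eqref{nubounds}, $G\to1$ and $\nu,\tilde\nu\to0$ as $\lambda\to\infty$ in $\G$. On the slits $G\tilde\nu=\overline G\nu$. Consequently the holomorphic functions
\[
X=G\,\frac{1+\tilde\nu}{1+\nu},\qquad Y=i\,\frac{1-\nu}{1+\nu}
\]
are real on each circle $|\zeta|=1$, apart from at most a simple pole at the one point where $\nu=-1$. Moreover $\Im Y>0$ on $D_\infty$. Given $\lambda_0\in D_\infty$, we can therefore choose real $a_1,a_2$ such that $\mathcal E=X-a_1-a_2Y$ vanishes at $\lambda_0$.

Suppose that $(a_1,a_2)\ne(1,0)$. Then $\mathcal E$ tends to $1-a_1-ia_2\ne0$, so its winding number along $\Gamma_R$ is zero for large $R$. Let $q$ be its winding number along a circle $|\zeta|=1+\tau$ close to a slit. By reflection the winding number along $|\zeta|=(1+\tau)^{-1}$ is $-q$. There is at most one pole in between, so $2q\ge-1$, that is $q\ge0$. The argument principle now shows that $\mathcal E$ has no zeros in $D_\infty$, which is a contradiction.

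Hence $X\equiv1$, i.e.\ $G(1+\tilde\nu)=1+\nu$. The same argument applied to $-\nu$ and $-\tilde\nu$ gives $G(1-\tilde\nu)=1-\nu$. Thus $G=1$ and $\tilde\nu=\nu$.
\end{proof}

Two sequences with the same limits of $d(b_n)$ and $\widehat b_n(k)$ can be interlaced, so they lead to the same solution. This completes the proof of Theorem \ref{determ}.

\section{The random case}

We prove Theorem \ref{random} with $\alpha_0=\e/3$. Let $X_n$ be the solution of $\partial\db X_n=-\xi_n$ with mean zero, and put
\[
B_n=\db X_n,\qquad Z_n=|B_n|^2-c_n .
\]
Then $\widehat B_n(k)=2i\widehat\xi_n(k)/\overline k$ and $c_n=\mathbb E|B_n|^2$. The coefficient $\widehat Z_n(l)$ has variance $O(\lb l\rb^{4\alpha-2}\log(2+|l|))$. By the standard Wiener chaos argument (see \cite{HL} for $\alpha=0$), almost surely $X_n$ converges in $C^{1-\alpha_0}$ and $Z_n$ converges in $B^{-2\alpha_0}_{\infty,\infty}$, to limits which do not depend on $\varrho$.

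\begin{lemma}\label{Anderson}
Almost surely $E_n$ converges, and for every $E\le E_\infty$ we have $u_n(0)=\mathcal M(B_n+f_n)$ with gradients $f_n$ which converge in $H^{1-\e}(\T^2)$. The limits do not depend on $\varrho$.
\end{lemma}

\begin{proof}
We use the exponential transform of \cite{HL}, see also \cite{MoOu}. The equation $(\partial\db+\xi_n-c_n+E')(e^{X_n}v)=0$ is equivalent to
\[
\dv(e^{2X_n}\nabla v)+4e^{2X_n}(Z_n+E')v=0 .
\]
Up to a convergent constant, $4e^{2X_n}Z_n=\dv F_n$ with $F_n$ convergent in $C^{1-2\alpha_0}$, and $v\dv F_n=\dv(vF_n)-F_n\cdot\nabla v$. So these are uniformly elliptic equations in divergence form whose coefficients converge in $C^{1-2\alpha_0}$.

For $a\in\R$ there is exactly one value $E'=E_n(a)$, the principal eigenvalue, for which there is a positive solution with $e^{-ax}v$ periodic. This solution is unique if $v(0)=1$. The function $E_n(a)$ is even and concave, and $E_n(0)=E_n$; see \cite{Ag}. The variational principle for $E_n(0)$ and G{\aa}rding's inequality bound $E_n(a)$ uniformly in $n$, locally in $a$. By Harnack's inequality and the Schauder estimates \cite[Chapter 8]{GT}, $\nabla\log v$ is then bounded in $C^{1-2\alpha_0}$. Since the positive solution of the limit equation is unique as well, $E_n(a_n)\to E_\infty(a)$ and the solutions converge whenever $a_n\to a$.

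We have $E_\infty(a)<E_\infty(0)$ for $a\ne0$. Otherwise the quotient of the two positive solutions would be a nonconstant positive solution on $\R^2$ of a uniformly elliptic equation $\dv(\rho\nabla w)=0$, contrary to Liouville's theorem. By concavity $E_\infty(a)$ decreases strictly to $-\infty$ on $[0,\infty)$. Hence there are convergent $a_n\ge0$ with $E_n(a_n)=\min(E,E_n)$. Take $f_n=\db\log v_n$ with the corresponding solutions, and recall that $C^{1-2\alpha_0}$ is compactly embedded in $H^{1-\e}$.
\end{proof}

\begin{lemma}
Almost surely, for all $E\le E_\infty$ and $T>0$, the gradients $b_n=B_n+f_n$ satisfy the assumptions of Theorem \ref{determ} with some $A<\infty$. The limits of $\widehat b_n(k)$ and $d(b_n)$ do not depend on $\varrho$.
\end{lemma}

\begin{proof}
Consider $B_n$ first. The sums in \eqref{H1} and \eqref{H2} belong to the first and, since $l\ne0$, to the second Wiener chaos. Their standard deviations are bounded by the right hand sides with $\alpha$ in place of $\e$. Let $M=\lb Q\rb$ in the first case and $M=\lb Q\rb\lb Q+l\rb$ in the second. The sums depend smoothly on $(z,t,1/n)\in\T^2\times[-T,T]\times[0,1]$, and a derivative costs a factor $O_T(M^3)$. By hypercontractivity and Sobolev's inequality on cubes of side $M^{-3}$, taking the supremum over these parameters costs a factor $C_{q,T}M^{12/q}$ in $L^q$ of the probability space. The number of $Q$, respectively $(Q,l)$, below a given $M$ is polynomial in $M$. For large $q$ the Borel-Cantelli lemma gives \eqref{H1} and \eqref{H2} for $B_n$, uniformly in $n$. All terms involving $f_n$ are handled by Cauchy-Schwarz, since $\|\widehat f_n\|_{\ell^2(Q)}\lesssim\lb Q\rb^{-1+\e}$.

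In $d(b_n)$ the terms involving $f_n$ converge, because $f_n$ converges in $H^{1-\e}$ and $B_n$ in $H^{-\e}$. It remains to consider
\[
d(B_n)=4\sum_{k\ne0}\varrho(k/n)^2(k/\overline k)^2|k|^{2\alpha-2}|\gamma_k|^2 .
\]
Without the factor $\varrho(k/n)^2$ this series converges almost surely when it is ordered by $|k|$. Indeed, the part with $|\gamma_k|^2-\sigma^2$ is a sum of independent centered terms with summable variances. For the part with $\sigma^2$ we use that $(k/\overline k)^2$ has angular mean zero, so that comparison with the integral gives $\sum_{0<|k|\le R}(k/\overline k)^2=O(R)$. Since $\varrho$ is radial, summation by parts shows that $d(B_n)$ tends to the sum of this series.
\end{proof}

Now Theorem \ref{determ} applies. The mean of $u_n+c_n$ tends to $E$, the other Fourier coefficients converge uniformly on $[-T,T]$, and \eqref{structuren} gives $|\widehat u_n(t,k)|\lesssim|\widehat\xi(k)|+1$. So the convergence takes place in $C([-T,T],H^s)$ for all $s<-1-\alpha$, and \eqref{structure} is the limit of \eqref{structuren}. Theorem \ref{random} is proved.

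The flow carries the Anderson Hamiltonian along with it:

\begin{kor}
In Theorem \ref{random}, the operators $-\partial\db-u_n(t)$ on $L^2(\T^2)$ converge in the norm resolvent sense for every $t\in\R$.
\end{kor}

\begin{proof}
By \eqref{slitdata}, \eqref{bstructure} and \eqref{box} we have $\sum_{k\in\Lambda_M}\widehat b_n(t,k)e_k/k=O(M^{-\frac13+})$. So, up to additive constants, $\Phi_n(t)=a_nx+\Phi_n^\circ$ with uniformly convergent periodic functions $\Phi_n^\circ$. With $\mathbf a_n=(a_n,0)$,
\[
4(\partial\db+u_n)=e^{-\Phi_n^\circ}(\nabla+\mathbf a_n)\cdot e^{2\Phi_n^\circ}(\nabla-\mathbf a_n)e^{-\Phi_n^\circ}.
\]
The operators between the outer exponentials are uniformly elliptic and converge in norm as maps from $H^1$ to $H^{-1}$. The claim follows from the Lax-Milgram lemma.
\end{proof}

\section{Open questions}

\begin{itemize}
\item[(1)] Energies above the ground state: Does Theorem \ref{random} hold locally in time for $E>E_\infty$? There is no real Miura variable in this case, and the bound $|\nu|\le1$ is lost.
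\item[(2)] Optimality: We have not tried to compute or to optimize $\alpha_0$. The limit of $Z_n$ and the drift exist for all $\alpha<\frac12$. Does the theorem hold in this whole range?
\item[(3)] Invariant measures: Unlike KdV, (NV) does not conserve the $L^2$-norm, and we do not claim that white noise is invariant. By \eqref{structure} the moduli of the high Fourier coefficients are almost conserved. Is there an invariant measure at this regularity, and is it singular with respect to white noise?
\end{itemize}

\end{document}
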